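\documentclass{amsart}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\R}{\mathbb{R}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tom}{\tilde\omega}

\begin{document}

\title{Hausdorff Measures and Lipschitz Rigidity of Nonlinear Cantor Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a Cantor repeller of a nonlinear conformal expanding map of class $C^2$. We show that a conformal Cantor repeller of the same dimension is a Lipschitz image of $X$ only if it is locally conformally equivalent to $X$. In particular, the bi-Lipschitz class of $X$ determines its conformal geometry. It therefore determines not only the inverse temperature given by Hausdorff measure, but a $C^*$-dynamical system. We deduce that bi-Lipschitz equivalent Schottky limit sets are M\"obius equivalent, and that the metric space underlying a disconnected quadratic Julia set determines the parameter up to complex conjugation. The theorem fails in class $C^{1,1}$.
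\end{abstract}
\maketitle

\section{Introduction}

We begin with an elementary remark. Let $T$ be a local homeomorphism of a compact metric space $X$ which satisfies a local scaling condition. Ionescu and Kumjian \cite{IK} proved that Hausdorff measure, when positive and finite, gives a KMS state at inverse temperature $\dim X$ on the $C^*$-algebra of $(X,T)$. The algebra and its time evolution are built from $T$. The inverse temperature, however, depends only on the metric space $X$ up to bi-Lipschitz equivalence. How much more does the metric space remember? In the basic example, a self-similar Cantor set, it forgets a great deal. The positions of the pieces are invisible, and even the ratio lists $(r,r^5)$ and $(r^2,r^3)$ give bi-Lipschitz equivalent sets (see \cite{RRW}). We show that this loss is peculiar to linear systems: a nonlinear Cantor set remembers its entire local conformal geometry.

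The Lipschitz classification of Cantor sets goes back to Cooper and Pignataro \cite{CP} and to Falconer and Marsh \cite{FM92}. It has been developed mainly for self-similar sets, where the invariants are arithmetic (see \cite{RRW,RZ}). Lipschitz surjections were studied by David and Semmes \cite{DS} and, for self-similar sets, in \cite{BK,RX,Gas}. For nonlinear sets there are strong flexibility results. Self-conformal Cantor sets of equal dimension are bi-H\"older equivalent with exponents arbitrarily close to $1$ \cite{Xi}, and quasi-self-similar circles of equal dimension are bi-Lipschitz equivalent \cite{FM89}. The rigidity theorems for nonlinear Cantor repellers that we know start from a map which already respects the dynamics \cite{Sul86,BF,PU} or is already holomorphic \cite{Lev,DFG}. We assume neither.

A conformal Cantor repeller is a Cantor set $X\subset\R^d$ on which a conformal $C^2$ map $T$ is expanding and exact. If $g_n$ is the inverse branch of $T^n$ along a backward orbit of $x\in X$, then the gradient of $\log|Dg_n|$ at $x$ converges. We call $X$ nonlinear if, for some $x$, the limit depends on the backward orbit (see Definition \ref{def:nonlinear}). For real analytic $T$ this excludes only the systems that are conformally conjugate to systems of similarities.

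Our main result (see Theorem \ref{thm:main}) concerns a nonlinear $X$ and an arbitrary conformal Cantor repeller $Y$ of the same dimension. If some Lipschitz map $X\to Y$ has an image of positive Hausdorff measure, then a conformal map carries an open subset of $X$ onto an open subset of $Y$. This in turn implies that $X$ and $Y$ are bi-Lipschitz equivalent. We then determine which repellers are Lipschitz images of $X$ (see Proposition \ref{pro:images}). We also show that the metric space $X$ determines a natural $C^*$-algebra together with its time evolution, up to passing to full corners and inner perturbations (see Proposition \ref{pro:algebra}). Linear domains $X$ are not treated here.

The proof rests on Hausdorff measure. Each backward orbit gives a limiting chart for $X$, in the sense of Sullivan \cite{Sul88}, and hence a version of Hausdorff measure. Two such versions differ on a small scale by a density which is an affine function of position, to first order. An entropy argument shows that a suitable Lipschitz map must match these densities, and so must match positions. The reduction to maps that scale measure by a constant comes from \cite{CP,DS}, and the use of an extremal map for this purpose from \cite{RX}. The entropy argument is related to the construction of asymptotic pairs in \cite{BHR}.

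The last section contains examples. Two Schottky limit sets are bi-Lipschitz equivalent only if they are M\"obius equivalent, which for Zariski dense groups means commensurability up to conjugacy. Two disconnected Julia sets of $z^2+c$ and $z^2+c'$ are bi-Lipschitz equivalent only if $c'=c$ or $c'=\bar c$. The final example shows that $C^2$ cannot be replaced by $C^{1,1}$.

\section{Preliminaries}\label{sec:prelim}

We write $\mu^\beta$ for $\beta$-dimensional Hausdorff measure. A $C^2$ map $g$ between open subsets of $\R^d$ is \emph{conformal} if at each point $Dg$ is a positive multiple $|Dg|$ of an orthogonal matrix. For $d=1$ this only says that $g'\ne0$. Differentiating $\langle Dg\,t,Dg\,u\rangle=|Dg|^2\langle t,u\rangle$ gives the usual formula
\begin{equation}\label{eq:second}
(Dg)^{-1}D^2g(t,u)=\langle q,t\rangle u+\langle q,u\rangle t-\langle t,u\rangle q,\qquad q=\nabla\log|Dg|.
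\end{equation}

A \emph{conformal Cantor repeller} is a Cantor set $X\subset\R^d$ together with a conformal map $T$, defined on a neighborhood of $X$, such that:
\begin{enumerate}
\item $T^{-1}(X)=X$;
\item $|DT^n|>1$ on $X$ for some $n$;
\item $T|_X$ is exact, that is, some iterate maps any given non-empty open subset of $X$ onto $X$.
\end{enumerate}
Such a map satisfies the local scaling condition of \cite{IK} with $\varphi=\log|DT|$. Let $G$ be its Renault-Deaconu groupoid and $c_\varphi$ the cocycle with $c_\varphi(x,1,Tx)=\varphi(x)$. By \cite[Theorem 3.4]{IK}, normalized Hausdorff measure gives a KMS state on $C^*(G)$ at inverse temperature $\beta=\dim X$ for the flow defined by $c_\varphi$.

We recall the standard description of $X$ (see \cite{PU}), replacing $T$ by an expanding iterate. There is a finite strongly connected directed graph, with range and source maps $r$ and $s$, and a partition of $X$ into small clopen sets $X_v$ indexed by the vertices. Each $X_v$ lies well inside a ball $\Omega_v$ centered at a point $p_v\in X_v$. To each edge $e$ corresponds a contracting inverse branch $g_e:\Omega_{s(e)}\to\Omega_{r(e)}$ of $T$, and
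\[
X_v=\bigsqcup_{r(e)=v}g_e(X_{s(e)}).
\]
A \emph{word} is a path $w=e_1\cdots e_n$ with $s(e_i)=r(e_{i+1})$. Vertices are words of length $0$. Put $g_w=g_{e_1}\circ\dots\circ g_{e_n}$ and $\lambda_w=|Dg_w(p_{s(w)})|$. The set $X_w=g_w(X_{s(w)})$ is a \emph{cylinder} of length $n$. With constants independent of $w$ we have
\begin{equation}\label{eq:distortion}
\begin{gathered}
|g_wx-g_wy|\asymp\lambda_w|x-y|,\qquad \|D^2g_w\|\lesssim\lambda_w,\\
\diam X_w\asymp\lambda_w,\qquad \dist(X_w,X\setminus X_w)\gtrsim\lambda_w,\qquad \mu^\beta(X_w)\asymp\lambda_w^\beta .
\end{gathered}
\end{equation}

A \emph{past} is a left-infinite path $\omega=\cdots e_{-2}e_{-1}$, and $s(\omega)=s(e_{-1})$. The pasts form a compact space in the product topology. For a word $w$ and $p=p_{s(w)}$ let
\[
L_w(x)=Dg_w(p)^{-1}\bigl(g_w(x)-g_w(p)\bigr).
\]
By \eqref{eq:distortion}, $\|L_{ew}-L_w\|_{C^2}\lesssim\lambda_w$. Hence the maps $L_{e_{-n}\cdots e_{-1}}$ converge in $C^2$ to a conformal embedding $L_\omega$ of $\Omega_{s(\omega)}$, the \emph{limit chart} of $\omega$. It depends continuously on $\omega$, and it satisfies $L_\omega(p)=0$ and $DL_\omega(p)=I$. Moreover,
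\begin{equation}\label{eq:chart}
\|L_{\omega w}-L_w\|_{C^2}\lesssim\lambda_w\qquad\text{and}\qquad L_{\omega w}=S\circ L_\omega\circ g_w,
\end{equation}
where $S$ is a similarity of ratio $\asymp\lambda_w^{-1}$. Hausdorff measure in this chart is the measure on $X_{s(\omega)}$ given by
\[
m_\omega(U)=\mu^\beta(L_\omega U)=\int_U|DL_\omega|^\beta\,d\mu^\beta .
\]
By \eqref{eq:chart}, $m_{\omega w}$ is a constant multiple of the pull-back of $m_\omega$ under $g_w$.

Finally, for $x\in X_{s(\omega)}$ put $b(\omega,x)=\nabla\log|DL_\omega|(x)$. This function is continuous, and
\begin{equation}\label{eq:b}
b(\omega w,x)=Dg_w(x)^{\mathsf T}\,b(\omega,g_wx)+\nabla\log|Dg_w|(x).
\end{equation}

\section{The Main Result}

In this section we prove that a Lipschitz map of full dimension on a nonlinear repeller forces a conformal equivalence. We first reformulate nonlinearity in the way in which it will be used.

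\begin{defn}\label{def:nonlinear}
A conformal Cantor repeller $X$ is \emph{nonlinear} if $b(\omega_1,x)\ne b(\omega_2,x)$ for some $x\in X$ and some pasts $\omega_1,\omega_2$.
\end{defn}

\begin{rem}
For $d=1$ such sets are called non-essentially affine \cite{Mor}. Suppose that $T$ is real analytic, as it always is when $d\ge2$, and that $X$ is not nonlinear. Then the maps $L_{\omega_2}\circ L_{\omega_1}^{-1}$ are similarities, so the limit charts turn every $g_e$ into a similarity.
\end{rem}

Let $\mathcal A_x$ be the affine span of the vectors $b(\omega,x)$, as $\omega$ varies, and let $W_x$ be the parallel linear subspace.

\begin{prop}\label{pro:span}
Let $X$ be a conformal Cantor repeller. There are non-zero linear subspaces $E_v\subset\R^d$ with the following properties.
\begin{itemize}
\item[i.] If $s(\omega)=v$, then $L_\omega(X_v)\subset E_v$. If $U\subset X_v$ is open and a $C^1$ function $F$ vanishes on $L_\omega(U)$, then $DF(z)t=0$ for all $z\in L_\omega(U)$ and $t\in E_v$. In particular, $L_\omega(U)$ affinely spans $E_v$ if $U\neq\emptyset$.
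\item[ii.] The space $\mathcal A_x$ has constant dimension $d_0$ and depends continuously on $x$. The affine map in \eqref{eq:b} is a bijection $\mathcal A_{g_wx}\to\mathcal A_x$, and $Dg_w(x)W_x=W_{g_wx}$.
\item[iii.] $X$ is nonlinear if and only if $E_v\subset W_{p_v}$ for all $v$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\kappa\ge1$ be the least dimension of a $C^1$ submanifold of $\R^d$ containing a non-empty open subset of $X$. Pulling back by suitable maps $g_w$, we see that each $X_v$ lies in a $\kappa$-dimensional manifold $M_v$. These manifolds are uniformly flat on small scales near $X$. Hence $L_\omega(X_v)$, a limit of magnified cylinders, lies in a $\kappa$-dimensional linear subspace $E_\omega$.

If $F$ vanishes on $L_\omega(U)$ and $DF(z)$ does not vanish on $E_\omega$, then near $z$ the set $L_\omega(U)$ lies in a manifold of dimension $\kappa-1$. This is impossible. Applying this fact to local defining functions of $L_\omega(M_v)$ at $0$, we find that $E_\omega$ is the tangent space of $M_v$ at $p_v$. So $E_\omega$ depends only on $v$, and (i) follows.

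The invertible affine map in \eqref{eq:b} sends $\mathcal A_{g_wx}$ into $\mathcal A_x$. The dimension of $\mathcal A_y$ is maximal on a non-empty open set of points $y$, and this set contains $g_wx$ for a suitable $w$. So the dimension is constant. This gives (ii), because $Dg_w^{\mathsf T}$ is a multiple of $Dg_w^{-1}$.

Let $p=p_v$ and $x\in X_v$. By (ii), $DL_w(x)W_x=Dg_w(p)^{-1}W_{g_wx}$ and $W_p=Dg_w(p)^{-1}W_{g_wp}$. For long words $w$ the spaces $W_{g_wx}$ and $W_{g_wp}$ are close. Therefore $DL_\omega(x)W_x=W_p$ for every $\omega$.

Suppose that $X$ is nonlinear, so that $d_0\geq1$. Choose $\omega_1,\omega_2$ with $b(\omega_1,p)\ne b(\omega_2,p)$, and put $\tau=L_{\omega_2}\circ L_{\omega_1}^{-1}$. Then $q=\nabla\log|D\tau|(0)$ is a non-zero vector of $W_p$, and $D\tau(z)W_p=W_p$ for all $z\in L_{\omega_1}(X_v)$. Apply (i) to the component of $D\tau(z)q$ orthogonal to $W_p$. It follows that $D^2\tau(0)(t,q)\in W_p$ for $t\in E_v$. By \eqref{eq:second} this vector is $|q|^2t$. Thus $E_v\subset W_p$. The converse in (iii) is clear.
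\end{proof}

Objects attached to a second repeller $Y$ carry a tilde, except for its cylinders $Y_w$.

\begin{thm}\label{thm:main}
Let $X,Y\subset\R^d$ be conformal Cantor repellers, and assume that $X$ is nonlinear. The following are equivalent.
\begin{itemize}
\item[(a)] $X$ and $Y$ are bi-Lipschitz equivalent.
\item[(b)] $\dim X=\dim Y=\beta$, and there is a Lipschitz map $f:X\to Y$ such that $\mu^\beta(f(X))>0$.
\item[(c)] Some conformal diffeomorphism $H$ between open subsets of $\R^d$ maps a non-empty open subset of $X$ onto an open subset of $Y$.
\end{itemize}
In this case one can take $H=\tilde L_{\tom}^{-1}\circ S\circ L_\omega$, with $S$ a similarity, in such a way that $H$ maps $X_v$, $v=s(\omega)$, onto an open subset of $Y$ and
\begin{equation}\label{eq:loop}
H\circ g_u=\tilde g_{\tilde u}\circ H\quad\text{on }X_v
\end{equation}
for some loops $u,\tilde u$ of positive length.
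\end{thm}

Clearly (a) implies (b). That (c) implies (a) is a consequence of the following lemma, whose self-similar version goes back to \cite{CP}.

\begin{lem}\label{lem:clopen}
Every non-empty clopen subset $U$ of a conformal Cantor repeller $X$ is bi-Lipschitz equivalent to $X$.
\end{lem}

\begin{proof}
It suffices to show that $U\cup C$ is equivalent to $U$ when $C=X_{w'}$ is a cylinder disjoint from $U$. Choose $X_w\subset U$, a loop $u$ of positive length at $s(w)$, and a cylinder $X_t\subset X_{s(w)}\setminus X_u$ with $s(t)=s(w')$. The cylinders $C_n=X_{wu^nt}$, $n\ge0$, are disjoint. Map $C$ onto $C_0$ and $C_n$ onto $C_{n+1}$ by the evident compositions of branches, and fix the rest of $U$. The maps $C_n\to C_{n+1}$ are uniformly bi-Lipschitz. They move points by $O(\lambda_{u^n})$, while $\dist(C_n,X\setminus C_n)\gtrsim\lambda_{u^n}$. So the resulting bijection is bi-Lipschitz.
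\end{proof}

From now on we assume (b). A \emph{triple} $\zeta=(\omega,\tom,h)$ consists of a past of $X$, a past of $Y$, and a non-constant Lipschitz map $h:X_v\to Y_{\tilde v}$, where $v=s(\omega)$ and $\tilde v=s(\tom)$. On the maps $h$ we use the topology of uniform convergence. Let $\Lambda(\zeta)$ be the Lipschitz constant of $\tilde L_{\tom}\circ h\circ L_\omega^{-1}$. The \emph{efficiency} of $\zeta$ is
\[
\frac{\tilde m_{\tom}(h(X_v))}{\Lambda(\zeta)^\beta\,m_\omega(X_v)}\le1 .
\]
Let $\theta$ be the supremum of all efficiencies. Restricting $f$ to a suitable cylinder shows that $\theta>0$.

Suppose that $h$ is not constant on a cylinder $X_u\subset X_v$. Let $u^h$ be the longest word with $h(X_u)\subset Y_{u^h}$, and define the \emph{zoom}
\[
\zeta u=\bigl(\omega u,\ \tom u^h,\ \tilde g_{u^h}^{-1}\circ h\circ g_u\bigr).
\]
Then $(\zeta u)u'=\zeta(uu')$. By \eqref{eq:chart}, when read in the limit charts, the map of $\zeta u$ is the restriction of the map of $\zeta$ to $X_u$, composed with similarities on both sides. We call $\zeta$ \emph{reduced} if $h(X_v)$ lies in no cylinder of length one. Every zoom is reduced. Let $Z$ be the set of reduced triples of efficiency $\theta$.

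\begin{lem}\label{lem:optimal}
The set $Z$ is non-empty and compact, and $\tilde m_{\tom}(h(X_v))$ is a continuous function on $Z$. For $\zeta\in Z$ and every clopen $U\subset X_v$,
\begin{equation}\label{eq:linear}
\tilde m_{\tom}(h(U))=\theta\Lambda(\zeta)^\beta\,m_\omega(U).
\end{equation}
Every zoom $\zeta u$ is defined, belongs to $Z$, and depends continuously on $\zeta$. Moreover $\tilde\lambda_{u^h}\asymp\lambda_u$, uniformly in $\zeta$ and $u$.
\end{lem}

\begin{proof}
Zooming by the word of length $0$ makes a triple reduced and does not change its efficiency. For reduced triples $\Lambda$ is bounded below, since the image has diameter bounded below. For triples of efficiency at least $\theta/2$ it is bounded above. By the Arzel\`a-Ascoli theorem, every sequence of triples with both properties has a subsequence converging to a reduced triple. Now $\Lambda$ is lower semicontinuous and the measure of the image is upper semicontinuous. So $\theta$ is attained and $Z$ is compact. On $Z$ the measure of the image equals $\theta\Lambda^\beta m_\omega(X_v)$, so it is also lower semicontinuous.

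Let $\Lambda_u\le\Lambda(\zeta)$ be the Lipschitz constant of $h|_{X_u}$ in the charts $L_\omega,\tilde L_{\tom}$. The definition of $\theta$, applied to $\zeta u$, gives $\tilde m_{\tom}(h(X_u))\le\theta\Lambda_u^\beta m_\omega(X_u)$. This is also true if $h$ is constant on $X_u$. Hence the inequality $\le$ holds in \eqref{eq:linear}, both for $U$ and for its complement. Since equality holds for $X_v$, it holds for $U$. It follows that $\Lambda_u=\Lambda(\zeta)$ and $\zeta u\in Z$. By \eqref{eq:chart}, $\Lambda(\zeta u)\asymp\Lambda(\zeta)\lambda_u/\tilde\lambda_{u^h}$, so $\tilde\lambda_{u^h}\asymp\lambda_u$. Finally, the word $u^h$ is a locally constant function of $\zeta$.
\end{proof}

Note that by \eqref{eq:linear} the images of disjoint clopen sets meet in a null set.

\begin{lem}\label{lem:full}
There are an integer $N$ and a non-empty compact set $Z_0\subset Z$, closed under zooming, such that the image of every triple in $Z_0$ contains a cylinder of length $N$.
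\end{lem}

\begin{proof}
Fix $\zeta\in Z$. We claim that there is an $N$ such that, for every $u$, some cylinder $Y_{u^hw}$ with $|w|=N$ is disjoint from $h(X_v\setminus X_u)$.

Put $V=Y_{u^h}$. By \eqref{eq:linear} and \eqref{eq:distortion}, $\tilde m_{\tom}(h(X_u))\ge\delta\,\tilde m_{\tom}(V)$ with $\delta>0$ independent of $u$. Since $h$ is Lipschitz, $h^{-1}(V)\setminus X_u$ is a disjoint union of cylinders $X_{u_j}$ with $\lambda_{u_j}\asymp\lambda_u$. Each word $u_j^h$ therefore extends $u^h$ by a bounded number of letters. The sets $h(X_{u_j})$ have total measure at most $(1-\delta)\tilde m_{\tom}(V)$.

For a triple in $Z$, consider the measure of the union of the cylinders of length $n$ that meet its image. This is a continuous function on $Z$, and as $n\to\infty$ it decreases to the measure of the image. By Dini's theorem there is an $n$ for which it is at most $1+\delta$ times that measure, throughout $Z$. Apply this to the triples $\zeta u_j$. For a suitable $N$ independent of $u$, the cylinders $Y_{u^hw}$, $|w|=N$, that meet some $h(X_{u_j})$ have total measure at most $(1-\delta^2)\tilde m_{\tom}(V)$. This proves the claim.

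Let $Z_0$ consist of the triples in $Z$ all of whose zooms have images containing a cylinder of length $N$. This set is closed, and it is closed under zooming. To see that it is not empty, choose $x\in X_v$ such that $h(x)$ is a density point of $K=h(X_v)$ with respect to cylinders. Let $u_n$ be the word of length $n$ with $x\in X_{u_n}$. Along a subsequence, $\zeta u_n\to\zeta^*$.

Fix a word $u$ by which $\zeta^*$ can be zoomed. The claim provides cylinders $V_n=Y_{(u_nu)^hw_n}$, $|w_n|=N$, in which $K$ coincides with $h(X_{u_nu})$. We may assume that $w_n=w$ is constant. The cylinder $V_n$ occupies a proportion of $Y_{u_n^h}$ that is bounded below, so the relative measure of $K$ in $V_n$ tends to $1$. By upper semicontinuity, the image of $\zeta^*u$ has full measure in $Y_w$. Being closed, it contains $Y_w$. Thus $\zeta^*\in Z_0$.
\end{proof}

For $\zeta\in Z_0$ let $V(\zeta)$ be the first cylinder of length $N$, in some fixed order, contained in $h(X_v)$. For $k\ge N$ the \emph{$k$-type} of $\zeta$ consists of the following data:
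\begin{itemize}
\item the vertices $v$ and $\tilde v$, and the cylinder $V(\zeta)$;
\item the words $e^h$, for the edges $e$ with $r(e)=v$;
\item the sets $h^{-1}(Y_w)$, for $|w|\le k$.
\end{itemize}
The maps $h$ are uniformly Lipschitz and the words $e^h$ have bounded length. So the $k$-type is a Borel function with finitely many values.

The next lemma says that a finite amount of information per scale cannot recover any direction of the vector $b$.

\begin{lem}\label{lem:entropy}
For every $k\ge N$ there are triples $\zeta^i=(\omega^i,\tom^i,h^i)\in Z_0$, $0\le i\le d_0$, and a point $\xi\in X$, with the following properties.
\begin{itemize}
\item[i.] If $u_n$ is the word of length $n$ with $\xi\in X_{u_n}$, then for each $n\ge0$ the triples $\zeta^0u_n,\dots,\zeta^{d_0}u_n$ have the same $k$-type.
\item[ii.] The vectors $b(\omega^i,\xi)$ are affinely independent.
\end{itemize}
\end{lem}

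\begin{proof}
Consider the Markov chain on $Z_0$ which moves from $\zeta$ to $\zeta e$, the edge $e$ being chosen uniformly among those with $r(e)=v$. Since $Z_0$ is compact and zooming is continuous, the chain has a stationary distribution. We obtain a stationary process $(\zeta_n,e_n)_{n\in\mathbb Z}$ with $\zeta_{n+1}=\zeta_ne_n$. Here $(e_n)$ is a stationary Markov chain which gives every word positive probability, and the first component of $\zeta_0$ is $\omega_0=\cdots e_{-2}e_{-1}$.

Let $\xi$ be the point coded by $e_0e_1\cdots$. Let $\eta_n$ be the pair formed by $e_n$ and the $k$-type of $\zeta_n$. We show that, with positive probability, the conditional law of $b(\omega_0,\xi)$ given $\eta_{[0,\infty)}$ is not carried by a proper affine subspace of $\mathcal A_\xi$. The lemma then follows by choosing $d_0+1$ suitable trajectories with the same $\eta_{[0,\infty)}$.

Write $\mathsf H$ for Shannon entropy and $\mathsf h$ for entropy rate. Both $\eta$ and $e$ take finitely many values, and $e_n$ is a function of $\eta_n$. Hence
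\begin{align*}
n\,\mathsf h(\eta)&=\mathsf H(\eta_{[-n,0)}\mid\eta_{[0,\infty)})\\
&\le\mathsf H(e_{[-n,0)}\mid\eta_{[0,\infty)})+\mathsf H(\eta_{[-n,0)})-\mathsf H(e_{[-n,0)}).
\end{align*}
The last two terms contribute $n(\mathsf h(\eta)-\mathsf h(e))+o(n)$. Since $\mathsf H(e_{[-n,0)}\mid e_{[0,\infty)})=n\,\mathsf h(e)$, we get
\begin{equation}\label{eq:info}
\mathsf H(e_{[-n,0)}\mid e_{[0,\infty)})-\mathsf H(e_{[-n,0)}\mid\eta_{[0,\infty)})=o(n).
\end{equation}
Let $P$ and $Q$ be the conditional laws of $e_{[-n,0)}$ given $\eta_{[0,\infty)}$ and given $e_{[0,\infty)}$, respectively. The left side of \eqref{eq:info} is the expected relative entropy of $P$ with respect to $Q$.

Now let $x\in X$ and let $\ell$ be a proper affine subspace of $\mathcal A_x$. Call a word $w$, with $x\in X_{s(w)}$, \emph{compatible} with $(x,\ell)$ if $b(\omega w,x)\in\ell$ for some $\omega$. There is an integer $l$ such that every pair $(x,\ell)$ has an incompatible word of length $l$. Indeed, it is enough to consider hyperplanes of $\mathcal A_x$ that meet a closed ball containing all values of $b$. These pairs form a compact set by Proposition \ref{pro:span}(ii). For each of them some past has $b(\omega,x)\notin\ell$. This persists for nearby pairs and for all pasts that share sufficiently many last letters with $\omega$.

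If $w$ is compatible with $(x,\ell)$, apply this fact to $g_wx$ and the preimage of $\ell$ under the bijection \eqref{eq:b}. We find a word $w'$ of length $l$ such that $w'w$ is incompatible with $(x,\ell)$. The transition probabilities of the reversed chain are bounded below. So there is a $\delta>0$ such that, for $n=jl$ and every $\ell$, the words of length $n$ compatible with $(\xi,\ell)$ have $Q$-measure at most $(1-\delta)^j$.

If the conditional law of $b(\omega_0,\xi)$ is carried by $\ell$, then $P$ is carried by these words. The relative entropy is then at least $-j\log(1-\delta)$. By \eqref{eq:info} this cannot happen almost surely.
\end{proof}

\begin{lem}\label{lem:affine}
There are a triple $\zeta\in Z_0$, a cylinder $V\subset h(X_v)$, and an affine map $A$ of $\R^d$ such that
\begin{equation}\label{eq:affine}
L_\omega=A\circ\tilde L_{\tom}\circ h
\end{equation}
on $h^{-1}(V)$.
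\end{lem}

\begin{proof}
For a triple $\zeta$ let $z(U)$ be the average of $L_\omega$ over $U$ with respect to $m_\omega$. Define $\tilde z$ in the same way from $\tilde L_{\tom}$ and $\tilde m_{\tom}$. Let $V\subset h(X_v)$ be a cylinder. Call $(a,\tilde a)$ a \emph{$k$-relation} for $(\zeta,V)$ if
\[
\langle a,z(h^{-1}V')\rangle-\langle\tilde a,\tilde z(V')\rangle
\]
has the same value for all cylinders $V'\subset V$ of length at most $k$. The $k$-relations form a linear space.

Fix $k$, and take $\zeta^i$, $\xi$ and $u_n$ from Lemma \ref{lem:entropy}. By property (i), the word $\tilde u_n=u_n^{h^i}$ does not depend on $i$. Define $C^1$ functions
\[
\psi_i=\log|DL_{\omega^i}|-\log|DL_{\omega^0}|,\qquad
\tilde\psi_i=\log|D\tilde L_{\tom^i}|-\log|D\tilde L_{\tom^0}|.
\]
Write $\zeta^0u_n=\zeta_n=(\omega_n,\tom_n,h_n)$. Up to constant factors, the two measures belonging to $\zeta^iu_n$ are $e^{\beta\psi_i\circ g_{u_n}}m_{\omega_n}$ and $e^{\beta\tilde\psi_i\circ\tilde g_{\tilde u_n}}\tilde m_{\tom_n}$.

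Let $V'\subset V(\zeta_n)$ be a cylinder of length at most $k$, and let $U=h_n^{-1}(V')$. The map of each triple $\zeta^iu_n$ carries $U$ onto $V'$, because these triples have the same $k$-type. Dividing \eqref{eq:linear} for $\zeta^iu_n$ by \eqref{eq:linear} for $\zeta_n$ gives
\begin{equation}\label{eq:averages}
\frac1{m_{\omega_n}(U)}\int_Ue^{\beta\psi_i\circ g_{u_n}}\,dm_{\omega_n}
=\frac{C_{i,n}}{\tilde m_{\tom_n}(V')}\int_{V'}e^{\beta\tilde\psi_i\circ\tilde g_{\tilde u_n}}\,d\tilde m_{\tom_n},
\end{equation}
where $C_{i,n}$ does not depend on $V'$.

Let $p$ and $\tilde p$ be the base points at $s(u_n)$ and $s(\tilde u_n)$, and put
\[
a_{i,n}=\lambda_{u_n}^{-1}Dg_{u_n}(p)^{\mathsf T}\nabla\psi_i(g_{u_n}p),\qquad
\tilde a_{i,n}=\lambda_{u_n}^{-1}D\tilde g_{\tilde u_n}(\tilde p)^{\mathsf T}\nabla\tilde\psi_i(\tilde g_{\tilde u_n}\tilde p).
\]
These vectors are bounded, since $\tilde\lambda_{\tilde u_n}\asymp\lambda_{u_n}$. By Taylor's formula and \eqref{eq:chart},
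\[
\psi_i(g_{u_n}x)=\psi_i(g_{u_n}p)+\lambda_{u_n}\langle a_{i,n},L_{\omega_n}(x)\rangle+o(\lambda_{u_n})
\]
uniformly in $x$, and likewise for $\tilde\psi_i$. Take logarithms in \eqref{eq:averages}, subtract the same equation for $V'=V(\zeta_n)$, and divide by $\beta\lambda_{u_n}$. Then pass to a subsequence along which $\zeta_n\to\zeta$, the cylinder $V(\zeta_n)=V$ is constant, and $(a_{i,n},\tilde a_{i,n})\to(a_i,\tilde a_i)$. The sets $h_n^{-1}(V')$ are eventually equal to $h^{-1}(V')$. We conclude that each $(a_i,\tilde a_i)$ is a $k$-relation for $(\zeta,V)$.

By Proposition \ref{pro:span}(ii), $a_{i,n}\in W_p$. The matrices $\lambda_{u_n}^{-1}Dg_{u_n}(p)$ are orthogonal, and $\nabla\psi_i(g_{u_n}p)\to b(\omega^i,\xi)-b(\omega^0,\xi)$. So $a_1,\dots,a_{d_0}$ is a basis of $W_{p_v}$, which contains $E_v$ because $X$ is nonlinear. Projecting $\tilde a$ orthogonally onto $\tilde E_{\tilde v}$ does not affect a relation. Hence the $k$-relations lying in $E_v\times\tilde E_{\tilde v}$ form a space $R_k$ of dimension at least $\dim E_v$.

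Now let $k\to\infty$ along a subsequence on which the triples just obtained converge, the cylinder $V$ is constant, and the spaces $R_k$ converge. Call the limits $\zeta$ and $R$. Every $(a,\tilde a)\in R$ is a $k$-relation for $(\zeta,V)$ for all $k$. By \eqref{eq:linear}, $h$ pushes the restriction of $m_\omega$ to $h^{-1}(V)$ forward to a multiple of $\tilde m_{\tom}|_V$. Therefore the continuous function
\[
F=\langle a,L_\omega\rangle-\langle\tilde a,\tilde L_{\tom}\circ h\rangle
\]
has the same average over all the sets $h^{-1}(V')$. These sets generate the Borel sets of $h^{-1}(V)$ modulo null sets, since for clopen $U\subset h^{-1}(V)$ the set $h^{-1}(h(U))$ contains $U$ and has the same measure. So $F$ is constant on $h^{-1}(V)$.

If $a=0$, then $\tilde a=0$, because $\tilde L_{\tom}(V)$ affinely spans $\tilde E_{\tilde v}$. Since $\dim R\ge\dim E_v$, the space $R$ is the graph of a linear map defined on all of $E_v$. As $L_\omega(X_v)\subset E_v$, this proves \eqref{eq:affine}.
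\end{proof}

We also need the fact that a Cantor repeller has no symmetries close to the identity. For holomorphic symmetries of Julia sets this principle is due to Levin \cite{Lev}.

\begin{lem}\label{lem:discrete}
There is an $\varepsilon>0$ such that every bijection $\sigma$ of $X_v$ with $\Lip(\sigma-\id)\le\varepsilon$ is the identity.
\end{lem}

\begin{proof}
Suppose that $\sigma(X_u)=X_u$. Let $x\in X_u$ and $t=\sigma(x)-x$. Choose $y\in X_u$ maximizing $\langle t,y\rangle$. Then $\langle t,\sigma(y)-y\rangle\le0$, so
\[
|t|^2\le\langle t,t-(\sigma(y)-y)\rangle\le|t|\,\varepsilon\diam X_u .
\]
For small $\varepsilon$, \eqref{eq:distortion} shows that $\sigma$ maps each $X_{ue}$ into itself, and hence onto itself. By induction $\sigma$ preserves every cylinder.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It remains to deduce (c), and the last assertion, from (b). Take $\zeta$ and $V$ from Lemma \ref{lem:affine}. By \eqref{eq:affine}, $h$ is a bi-Lipschitz bijection from $h^{-1}(V)$ onto $V$. Let $Z_1\subset Z$ be the closure of the set of zooms $\zeta u$ with $X_u\subset h^{-1}(V)$. It is closed under zooming.

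By \eqref{eq:chart} and Lemma \ref{lem:optimal}, these zooms satisfy \eqref{eq:affine} on their whole domain, with affine maps from a bounded set. Also $\dist(h(X_u),Y\setminus h(X_u))\gtrsim\lambda_u$, so their images are unions of cylinders of bounded length. Both properties pass to all triples in $Z_1$. Moreover, every past of $X$ occurs in some triple of $Z_1$. To see this, zoom along words that end in longer and longer final segments of the given past, and take a limit.

Only finitely many maps $h$ occur in $Z_1$. Indeed, let $\zeta_n\to\zeta$ in $Z_1$. After passing to a subsequence, the affine maps $A_n$ converge, and all the $h_n$ have the same image as $h$. On this image $h_n^{-1}=L_{\omega_n}^{-1}\circ A_n\circ\tilde L_{\tom_n}$, and the right side converges in $C^1$ on a neighborhood of it. Hence $\Lip(h_n^{-1}\circ h-\id)\to0$. By Lemma \ref{lem:discrete}, $h_n=h$ for large $n$. Finiteness now follows from compactness.

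The space of pasts is thus covered by finitely many closed sets, one for each $h$. One of them has interior, and so contains all pasts ending in some word $w$. By Proposition \ref{pro:span}(ii) and nonlinearity, there are triples $(\omega_1,\tom_1,h)$ and $(\omega_2,\tom_2,h)$ in $Z_1$, with the same $h$, and a point $x$ such that $b(\omega_1,x)\ne b(\omega_2,x)$. Let $A_1,A_2$ be their affine maps and $B_1,B_2$ the linear parts. Put
\[
\tau=L_{\omega_2}\circ L_{\omega_1}^{-1},\qquad\tilde\tau=\tilde L_{\tom_2}\circ\tilde L_{\tom_1}^{-1}.
\]
On the set $\tilde L_{\tom_1}(h(X_v))$ we have
\begin{equation}\label{eq:two}
\tau\circ A_1=A_2\circ\tilde\tau,\qquad \log|D\tau|\circ A_1=\log|D\tilde\tau|+\text{const}.
\end{equation}
The first identity comes from \eqref{eq:affine}. The second comes from \eqref{eq:linear}: the map $h$ carries each $m_{\omega_i}$ to a multiple of $\tilde m_{\tom_i}$, so it matches their continuous relative densities.

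By Proposition \ref{pro:span}(i) for $Y$, we may differentiate these identities in any direction $t\in\tilde E_{\tilde v}$, and the first one twice. We do so at $y=\tilde L_{\tom_1}(h(x))$. Let $q=\nabla\log|D\tau|(A_1y)$, which is not zero, and $\tilde q=\nabla\log|D\tilde\tau|(y)$. Using \eqref{eq:second} we obtain
\begin{gather*}
D\tau\,B_1t=B_2D\tilde\tau\,t,\qquad\langle q,B_1t\rangle=\langle\tilde q,t\rangle,\\
D\tau\bigl(2\langle q,B_1t\rangle B_1t-|B_1t|^2q\bigr)=B_2D\tilde\tau\bigl(2\langle\tilde q,t\rangle t-|t|^2\tilde q\bigr).
\end{gather*}
Together these give
\[
|B_1t|^2\,D\tau\,q=|t|^2\,B_2D\tilde\tau\,\tilde q\qquad\text{for all }t\in\tilde E_{\tilde v}.
\]
Since $D\tau\,q\ne0$, the ratio $|B_1t|/|t|$ is constant on $\tilde E_{\tilde v}\setminus\{0\}$. It is not zero, by \eqref{eq:affine}. So $A_1$ agrees on $\tilde E_{\tilde v}$ with a similarity $S^{-1}$ of $\R^d$, and $h=\tilde L_{\tom_1}^{-1}\circ S\circ L_{\omega_1}$ on $X_v$. The image of $h$ is open in $Y$. This proves (c).

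By \eqref{eq:chart}, all zooms of this triple have the same form. Along an infinite path two of them have the same map. The earlier of the two satisfies \eqref{eq:loop}, and $\tilde u$ has positive length because the map is injective.
\end{proof}

Balka and Keleti proved that a compact ultrametric space can be mapped by a Lipschitz map onto any compact metric space whose upper box dimension is smaller than its own Hausdorff dimension \cite[Corollary 1.7]{BK}. Our theorem supplies the critical case.

\begin{prop}\label{pro:images}
Let $X,Y\subset\R^d$ be conformal Cantor repellers, with $X$ nonlinear. Then $Y$ is a Lipschitz image of $X$ if and only if $\dim Y<\dim X$ or condition \emph{(c)} of Theorem \ref{thm:main} holds.
\end{prop}

\begin{proof}
By \eqref{eq:distortion}, $X$ is bi-Lipschitz equivalent to an ultrametric space, and the box dimension of $Y$ is $\dim Y$. Lipschitz maps do not increase dimension. Now combine the result just quoted with Theorem \ref{thm:main}.
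\end{proof}

We close this section by returning to operator algebras. The groupoid $G$ changes when $T$ is replaced by an iterate, so the metric space cannot determine it. We enlarge it to the \'etale groupoid $\mathcal G_X$ of germs of those homeomorphisms between open subsets of $X$ which extend to conformal maps. It contains $G$ as an open subgroupoid, and the cocycle $c_X(\gamma)=-\log|D\gamma|$ extends $c_\varphi$. Let $\alpha^X$ be the flow on $C^*_r(\mathcal G_X)$ defined by $c_X$ (see \cite[Section II.5]{Ren}).

\begin{prop}\label{pro:algebra}
Let $X,Y\subset\R^d$ be bi-Lipschitz equivalent conformal Cantor repellers, with $X$ nonlinear. There are clopen sets $U\subset X$ and $V\subset Y$, a function $F\in C(U,\R)$, and an isomorphism of full corners
\[
\Phi:1_UC^*_r(\mathcal G_X)1_U\to1_VC^*_r(\mathcal G_Y)1_V
\]
such that $\Phi(C(U))=C(V)$ and $\Phi^{-1}\alpha^Y_t\Phi=\Ad(e^{-itF})\circ\alpha^X_t$. It carries the measure $e^{\beta F}\mu^\beta$ on $U$ to $\mu^\beta$ on $V$.
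\end{prop}

\begin{proof}
Take $H$ from Theorem \ref{thm:main}, and put $U=X_v$, $V=H(U)$ and $F=\log|DH|$. Conjugation by $H$ is an isomorphism $\mathcal G_X|_U\to\mathcal G_Y|_V$, and
\[
c_Y(H\gamma H^{-1})=c_X(\gamma)-F(r(\gamma))+F(s(\gamma)).
\]
The corners are full because both groupoids are minimal, by exactness. The last assertion is the change of variables formula for Hausdorff measure.
\end{proof}

\section{Examples}

\subsection{Schottky groups}

By a Schottky group we mean a convex cocompact free group $\Gamma$, of rank at least two, of M\"obius transformations of $\R^d\cup\{\infty\}$. We allow reversal of orientation, and we normalize so that $\infty$ is not in the limit set $X$. Then $X$ is the space of infinite reduced words in the generators. Let $T$ act as $a^{-1}$ near the words beginning with $a$. This makes $X$ a conformal Cantor repeller (see \cite{Bow}).

For $g\in\Gamma\setminus\{1\}$, the function $|Dg(x)|$ is a multiple of $|x-g^{-1}(\infty)|^{-2}$. Hence
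\[
b(\omega,x)=-2\,\frac{x-z}{|x-z|^2},
\]
where $z\in X$ is the infinite reduced word obtained by inverting the past $\omega$. So $X$ is nonlinear.

\begin{prop}
Let $\Gamma_1,\Gamma_2$ be Schottky groups with limit sets $X,Y\subset\R^d$ of the same dimension. The following are equivalent: $Y$ is a Lipschitz image of $X$; the sets $X$ and $Y$ are bi-Lipschitz equivalent; some M\"obius transformation maps $X$ onto $Y$. If $Y$ lies in no proper subsphere, these conditions hold if and only if a conjugate of $\Gamma_1$ is commensurable with $\Gamma_2$.
\end{prop}

\begin{proof}
Suppose that $Y$ is a Lipschitz image of $X$. Limit charts are limits of M\"obius maps, so the map $H$ of Theorem \ref{thm:main} is M\"obius. By \eqref{eq:loop}, $Hg=\tilde gH$ on $X_v$, for loxodromic elements $g\in\Gamma_1$ and $\tilde g\in\Gamma_2$ with $g(X_v)\subset X_v$. This identity extends to the smallest subsphere containing $X_v$, which is $g$-invariant. Hence
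\[
H(g^{-n}X_v)=\tilde g^{-n}H(X_v)\qquad\text{for all }n.
\]
The sets $X_v$ and $H(X_v)$ are neighborhoods, in $X$ and $Y$, of the attracting fixed points of $g$ and $\tilde g$. So the sets $g^{-n}X_v$ and $\tilde g^{-n}H(X_v)$ exhaust $X$ and $Y$, apart from one point each. Thus $H(X)=Y$. The other two implications are clear.

If $Y$ lies in no proper subsphere, its stabilizer is discrete, since the identity component fixes $Y$ pointwise. The subgroups $H\Gamma_1H^{-1}$ and $\Gamma_2$ act cocompactly on the hyperbolic convex hull of $Y$, so they have finite index in the stabilizer. Conversely, commensurable groups have the same limit set.
\end{proof}

\subsection{Quadratic Julia sets}

Let $T_c(z)=z^2+c$, with $c$ outside the Mandelbrot set. Its Julia set $J_c$ is a conformal Cantor repeller. The associated $C^*$-algebra is $\mathcal O_2$ for every $c$, and only the flow varies.

We check that $J_c$ is nonlinear. Let $g_n$ be the inverse branches of $T_c^n$ along a backward orbit of $x$. The vector $b$ is the complex conjugate of $B(x)=-\sum_{n\ge1}g_n'(x)/g_n(x)$. Suppose that this never depends on the orbit. The product of all $2^n$ inverse branches of $T_c^n$ at $x$ is $T_c^n(0)-x$. Averaging over backward orbits therefore gives
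\[
B(x)=-\sum_{n\ge1}\frac{2^{-n}}{x-T_c^n(0)} .
\]
On the other hand $B(z)=2zB(T_cz)+1/z$ on $J_c$, so the meromorphic function $B$ is odd. Its poles are then symmetric, and $-c=T_c^n(0)$ for some $n\ge1$. Since $c\ne0$, we have $n\ge2$ and $T_c^{n+1}(0)=T_c^2(0)$. This is impossible, because the orbit of $0$ tends to infinity.

\begin{prop}
Let $c,c'$ lie outside the Mandelbrot set. Then $J_c$ and $J_{c'}$ are bi-Lipschitz equivalent if and only if $c'\in\{c,\bar c\}$. Moreover, $J_{c'}$ is a Lipschitz image of $J_c$ if and only if $\dim J_{c'}<\dim J_c$ or $c'\in\{c,\bar c\}$.
\end{prop}

\begin{proof}
By Proposition \ref{pro:images}, it suffices to show that $c'\in\{c,\bar c\}$ whenever the map $H$ of Theorem \ref{thm:main} exists. Replacing $c'$ by its conjugate if necessary, we may assume that $H$ is holomorphic. Then \eqref{eq:loop} holds on a neighborhood of the fixed point $p$ of $g=g_u$.

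Let $G_c$ be the Green function of $J_c$, and put $\phi_1=G_c$ and $\phi_2=G_{c'}\circ H$. Near $p$ both functions are continuous, vanish on $J_c$, and are positive and harmonic off $J_c$. They satisfy $\phi_i\circ g=2^{-n_i}\phi_i$ for some positive integers $n_i$. Let $D$ be the component of $\{G_c<\varepsilon\}$ containing $p$, for a small regular value $\varepsilon$. Then $g(\overline D)\subset D$.

By the maximum principle, the values of $\phi_1/\phi_2$ on $D\setminus J_c$ lie between its extreme values on $\partial D$. Its values on $g(\partial D)$ are those on $\partial D$ multiplied by $2^{n_2-n_1}$. So $n_1=n_2$, and the maximum is attained at an interior point. Since $D\setminus J_c$ is connected, $\phi_1$ is a constant multiple of $\phi_2$ on $D$.

Let $t=G_c(0)$. The critical points of $G_c$ are the iterated preimages of $0$, and they lie on the levels $2^{-n}t$. Let $\mathcal R$ be a component of $\{2^{-n}t<G_c<2^{1-n}t\}$, with $n\ge1$. Let $\Phi_c$ be the B\"ottcher coordinate and $w=\Phi_c(c)$. Then $\Phi_c\circ T_c^n$ maps $\mathcal R$ conformally onto the round annulus $\{|w|^{1/2}<|z|<|w|\}$. The critical point of $G_c$ on the outer boundary of $\mathcal R$ corresponds to $w$. The one on the inner boundary corresponds to the two points $\pm\sqrt w$.

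For large $n$, some such $\mathcal R$ has its closure in $D$. Since $\phi_1/\phi_2$ is constant, $H$ maps it onto an annulus of the same kind for $c'$, preserving the outer and inner boundaries and the critical points on them. The induced map of round annuli has the form $z\mapsto\rho z$. With $w'=\Phi_{c'}(c')$ we get $\rho w=w'$ and $\rho\sqrt w=\pm\sqrt{w'}$. Hence $\rho=1$ and $w=w'$. By a theorem of Douady and Hubbard \cite{DH}, the map $c\mapsto\Phi_c(c)$ is injective outside the Mandelbrot set. So $c=c'$.
\end{proof}

Thus, for fixed $c$, at most one other parameter on the level set $\{c':\dim J_{c'}=\dim J_c\}$ gives the same metric space up to bi-Lipschitz equivalence, although all of them give the same algebra and the same inverse temperature.

\subsection{A family of class $C^{1,1}$}

Our last example lies just outside the hypotheses of Theorem \ref{thm:main}, and the conclusion fails for it. Let $g_0,g_1,g_2$ be real analytic contractions of $[0,1]$ with positive derivatives and disjoint images, arranged from left to right, with $g_0(0)=0$ and $g_2(1)=1$. Take $g_0$ affine and $g_1$ not affine. The attractor $X$ is nonlinear: the past $\cdots000$ gives $b=0$, while the past $\cdots001$ gives $b=g_1''/g_1'$.

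Let $I_1,I_2$ be the two gaps between the images. The gaps of $X$ are the intervals $g_w(I_j)$, and $X$ has Lebesgue measure zero. For $t>0$ let $h_t$ be the bi-Lipschitz map with $h_t(0)=0$ which has slope $t$ on the gaps $g_w(I_1)$ and slope $1$ on the gaps $g_w(I_2)$. Put $Y_t=h_t(X)$.

The maps $g_i$ preserve the two kinds of gaps. So the derivative of $h_t\circ g_i\circ h_t^{-1}$ equals $g_i'\circ h_t^{-1}$ almost everywhere, and this function is Lipschitz. Therefore $Y_t$ is the repeller of an expanding map of class $C^{1,1}$. It is bi-Lipschitz equivalent to $X$, and it has the same cocycle $c_\varphi$.

Suppose that a $C^1$ diffeomorphism $H$ maps a non-empty open subset of $Y_t$ onto an open subset of $X$. That subset contains a gap endpoint $y=h_t(g_w(0))$. The gaps $h_t(g_wg_0^nI_j)$, $j=1,2$, converge to $y$. Their lengths are comparable to each other and to their distance from $y$, and the ratio of their lengths tends to $t|I_1|/|I_2|$. The same is true of their images under $H$, relative to $H(y)$.

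Now $H(y)$ is a gap endpoint of $X$, so it equals $g_{w'}(0)$ or $g_{w'}(1)$ for some $w'$. The image gaps therefore have the form $g_{w'}g_i^m(J)$, where $i\in\{0,2\}$ is fixed and $J$ ranges over a finite set of gaps. For each $J$, the length of $g_i^m(J)$ is asymptotic to a constant times the $m$-th power of the multiplier of $g_i$. So the limiting ratio belongs to a countable set which depends only on $X$.

Hence, for all but countably many $t$, the set $Y_t$ is bi-Lipschitz equivalent to $X$ but not even locally $C^1$ equivalent to it. The second derivative is exactly what allows Hausdorff measure to record the positions of the pieces.

\end{document}
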